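\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{\pm 1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\diag}{\operatorname{diag}}

\title{Distribution-Free Learning of Functions of\\ Polynomial Thresholds in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

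\begin{document}

\maketitle

\begin{abstract}
We show that any Boolean function of $m$ polynomial threshold functions of degree $k$ over $\bits^n$, with arbitrary real weights, can be learned under every distribution in time $2^{\widetilde O(n^{1-1/(km+1)})}$ for all constants $k$ and $m$. The learner uses only statistical queries. A subexponential algorithm for $k=1$ was recently found by Alman, Patel, and Servedio \cite{APS}. To our knowledge, no $2^{o(n)}$-time algorithm was known even for an intersection of two quadratic threshold functions.

These functions can have threshold degree $\Omega(n)$. We prove that this obstacle disappears once an error of $n^{-n}$ is allowed: on every subset of the cube, there is a polynomial of sublinear degree that has maximum absolute value $1$ and has the correct sign wherever its absolute value exceeds $n^{-n}$. The proof combines Hilbert functions, Siegel's lemma, and Diophantine approximation.
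\end{abstract}

\section{Introduction}
Many of the fastest distribution-free learning algorithms work by writing the target as a halfspace over a fixed set of features, usually the monomials of low degree \cite{KS,KOS}. Feldman, Kamath, and Srebro \cite{FKS} asked whether every class that is learnable from statistical queries under all distributions has such a representation. Building on \cite{DKR}, Patel \cite{Patel} showed that a certain subclass of DNFs does not. It is then natural to ask which of the basic classes that have resisted the polynomial method can be learned after all.

In this note, we study functions defined by a few polynomial inequalities. Let $\calC_{m,k}$ be the class of all functions on $\bits^n$ of the form
\[
 f(x)=g\bigl(\sgn a_1(x),\dots,\sgn a_m(x)\bigr),
\]
where $g:\bits^m\to\bits$ is arbitrary and $a_1,\dots,a_m$ are real polynomials of degree at most $k$. For constant $m$ and $k$, these are the semialgebraic sets of constant complexity, restricted to the cube. They include unions and intersections of a few ellipsoids, and classifiers computed by neural networks with a constant number of piecewise polynomial units. Our main result is that all of them can be learned in subexponential time.

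\begin{theorem}
\label{thm:main}
The class $\calC_{m,k}$ can be learned to error $\eps$ in the distribution-free statistical query model with running time, number of queries, and inverse tolerance at most
\[
 \exp\Bigl((km\log n)^{O(1)}\cdot n^{1-\frac{1}{km+1}}\Bigr)\cdot\poly(1/\eps).
\]
\end{theorem}

The same bound then holds for PAC learning, even with random classification noise at any constant rate below $1/2$ \cite{Kearns}. For example, an intersection of two quadratic threshold functions can be learned in time $2^{\widetilde O(n^{4/5})}$. The bound is $2^{o(n)}$ as long as $km\le c\log n/\log\log n$ for a small constant $c>0$.

When all the $a_i$ have small integer weights, rational approximation gives a quasi-polynomial time algorithm \cite{BRS,KOS}. In general, however, weights of size $2^{\Omega(n^k)}$ are needed \cite{Podolskii}. Already an intersection of two halfspaces can have threshold degree $\Omega(n)$ \cite{Sherstov}, and intersections of two integer halfspaces in dimension $d$ can have sign rank $2^{\Omega(d)}$ \cite{BJ}. Alman, Patel, and Servedio \cite{APS} got around these barriers for $k=1$, learning functions of $m$ halfspaces in $\R^d$ in time $2^{\sqrt d(\log d)^{O(m)}}$, and Lu \cite{Lu} obtained $2^{O(\sqrt d)}$ for an intersection of two. Applying these algorithms to $\calC_{m,k}$ requires $d=\Theta(n^k)$, so they do not beat the trivial bound $2^{O(n)}$ for any $k\ge2$. Intersections of quadratic threshold functions have been studied under the Gaussian distribution \cite{DKMRT}, but we know of no earlier distribution-free algorithm running in time $2^{o(n)}$.

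Our learner also shows that the quasi-polynomial bound for small weights survives when one of the polynomials is unrestricted. This covers, for instance, the intersection of a majority with an arbitrary halfspace.

\begin{theorem}
\label{thm:one}
Consider the functions in $\calC_{m,k}$ for which each of $a_2,\dots,a_m$ has integer coefficients whose absolute values sum to at most $\omega$. They can be learned as in Theorem~\ref{thm:main} with the bound $n^{O(km^2(\log\omega+k\log n))}\cdot\poly(1/\eps)$.
\end{theorem}

We do not know whether all of $\calC_{m,k}$ can be learned in quasi-polynomial time. For $k=1$ and constant $m\ge 2$, Theorem~\ref{thm:main} is slower than \cite{APS}; its content is the case $k\ge2$.

The proof has three steps. We first use integrality to find a low-degree polynomial on whose support each $\ln|a_i|$ varies by little more than $n$, rather than $n^k$. This is still too much for rational approximation. We therefore concentrate on the points where a random monomial in $|a_1|,\dots,|a_m|$ is nearly maximal. On these points, each $a_i$ can be replaced by another monomial that has the same sign and varies much less. The result is a polynomial that has the sign of $f$ wherever it is not extremely small. Finally, outlier removal in the style of Blum, Frieze, Kannan, and Vempala \cite{BFKV} turns such polynomials into a weak learner.

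\medskip
\textbf{Statement on AI Usage.} The results and the text of this note were produced by an AI system.

\section{Preliminaries}
\paragraph{Conventions.}
Random variables are written in bold, $\sgn(0)=1$, and $n$ is larger than an absolute constant. The vector $\Phi_j(x)\in\bits^{D_j}$ lists the multilinear monomials of degree at most $j$, so $D_j\le\min\{(n+1)^j,2^n\}$. If $a$ has no zero on a finite set $X$, its \emph{spread} on $X$ is $\max_X\ln|a|-\min_X\ln|a|$.

\subsection{The Statistical Query Model}
In the model of Kearns \cite{Kearns}, a target $f$ and a distribution $\calD$ on $\bits^n$ are both hidden from the learner. The learner may submit a function $\psi:\bits^n\times\bits\to[-1,1]$ with a tolerance, and receives $\E_{\bx\sim\calD}[\psi(\bx,f(\bx))]$ up to an adversarial error no larger than the tolerance. A hypothesis $h$ has error $\Pr_{\bx\sim\calD}[h(\bx)\ne f(\bx)]$, and its advantage is $1/2$ minus its error. We say that a learner has \emph{complexity} $T$ if its running time, the time to evaluate its queries and hypothesis, and its inverse tolerance are all at most $T$. By boosting, a small advantage is enough.

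\begin{theorem}[Aslam and Decatur \cite{AD}]
\label{thm:boosting}
If a class has a statistical query learner of complexity $T$ that achieves advantage $\gamma$ under every distribution, then it can be learned to error $\eps$ under every distribution with complexity $\poly(T,1/\gamma,1/\eps)$.
\end{theorem}

\subsection{Polynomial Threshold Functions}
We use two standard consequences of Cramer's rule and Hadamard's inequality (cf.\ \cite{Muroga}).

\begin{lemma}
\label{lem:cramer}
$(i)$ Let $v_1,\dots,v_s$ be linearly independent vectors with entries in $\bits$. Express any collection of $\pm1$ vectors in their span in this basis. Then every minor of the matrix of coefficients has absolute value at most $s^{s/2}$.

$(ii)$ Every threshold function of degree $k$ is the sign of a polynomial of degree at most $k$ that has no zero on $\bits^n$ and has spread at most $(n+1)^{2k}$ there.
\end{lemma}

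\begin{proof}
For $(i)$, restrict to $s$ coordinates on which the $v_i$ remain independent. Up to sign, each minor is a ratio of two $s\times s$ determinants with entries $\pm1$. The numerator is at most $s^{s/2}$ in absolute value and the denominator is a nonzero integer.

For $(ii)$, call the function $\sigma$. The polyhedron $\{w:\sigma(x)\langle w,\Phi_k(x)\rangle\ge1\text{ for all }x\}$ is nonempty and contains no line, so it has a vertex. The coordinates of a vertex $w$ are at most $D_k^{D_k/2}$ in absolute value. Hence $1\le|\langle w,\Phi_k(x)\rangle|\le D_k^{D_k}$, and the spread is at most $D_k^2$.
\end{proof}

From now on the polynomials $a_i$ are chosen as in $(ii)$, unless their weights are specified. The next lemma is Newman's construction \cite{Newman}, used as in Beigel, Reingold, and Spielman \cite{BRS}.

\begin{lemma}
\label{lem:newman}
Let $g:\bits^m\to\bits$, let $w\ge1$ be an integer, and put $r=6mw$. There is a polynomial $Q(z_1,\dots,z_m)$ of degree at most $r$ in each variable such that

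$(i)$ if $e^{-w}\le|z_i|\le e^w$ for all $i$, then $g(\sgn z_1,\dots,\sgn z_m)\,Q(z)$ is positive, and it is at least $1$ if moreover $|z_i|\ge1$ for all $i$;

$(ii)$ $|Q(z)|\le2^{m+1}\prod_i\max\{1,|z_i|\}^r$ for all $z\in\R^m$.
\end{lemma}

\begin{proof}
Let
\[
 N(t)=\prod_{j=-w}^{w}\Bigl(\frac{t+e^j}{1+e^j}\Bigr)^{2m},
 \qquad
 Q(z)=2\sum_{\sigma\in\bits^m}g(\sigma)\prod_{i=1}^mN(\sigma_iz_i).
\]
Since $0\le N(t)\le\max\{1,|t|\}^r$, we get $(ii)$. For $t\in[e^{-w},e^w]$, each ratio $|t-e^j|/(t+e^j)$ is at most $1$, and the ratio with $j$ closest to $\ln t$ is at most $\tanh(1/4)\le1/4$. Thus $N(-t)\le16^{-m}N(t)$. In the setting of $(i)$, the terms with $\sigma\ne\sgn z$ therefore add up to at most a $(1+16^{-m})^m-1\le1/2$ fraction of the term with $\sigma=\sgn z$. So $g(\sgn z)Q(z)\ge\prod_iN(|z_i|)$, which gives $(i)$.
\end{proof}

\section{The Representation}
We work with an approximate and hereditary version of the weak representations of Aspnes, Beigel, Furst, and Rudich \cite{ABFR}.

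\begin{definition}[Representability]
A function $f:\bits^n\to\bits$ is \emph{$(\Delta,\eta)$-representable} if for every nonempty $X\subseteq\bits^n$ there is a polynomial $P$ of degree at most $\Delta$ with
\[
 \max_{x\in X}|P(x)|=1
 \qquad\text{and}\qquad
 f(x)P(x)\ge-\eta\quad\text{for all }x\in X.
\]
\end{definition}

It is enough to find $P$ with $\max_X|P|\ge1$, since we can scale it down. Our aim is to prove the following.

\begin{theorem}
\label{thm:formal}
Representability has the following two properties.

$(i)$ Every $f\in\calC_{m,k}$ is $(\Delta,n^{-n})$-representable for $\Delta=(km\log n)^{O(1)}\cdot n^{1-1/(km+1)}$.

$(ii)$ For $\Delta\ge1$, the class of $(\Delta,D_\Delta^{-9})$-representable functions can be learned to error $\eps$ with complexity $\poly(D_\Delta,1/\eps)$.
\end{theorem}

Theorem~\ref{thm:main} follows because $n^{-n}\le2^{-9n}\le D_\Delta^{-9}$. The error in $(i)$ cannot be removed. Indeed, if $\eta=0$, we could apply the definition to the cube, then to the zeros of the resulting polynomial, and so on. Adding these polynomials with rapidly decreasing weights would sign-represent $f$, and this requires degree $\Omega(n)$ for some $f\in\calC_{2,1}$ \cite{Sherstov}.

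\subsection{Spread Upper Bound}
We begin by reducing the spread of the $a_i$. Fix an integer $K$ with $2k\le K\le n$, and put
\[
 \rho=(4n/K)^k,\qquad B=4\rho K\ln(n+1).
\]
Note that $B\ge2\rho\ln(2D_K)$ and $B\ge n\ln n$. The \emph{Hilbert function} of a set $X\subseteq\bits^n$ is $h_X(j)=\dim\operatorname{span}\{\Phi_j(x):x\in X\}$. Equivalently, it is the dimension of the space of polynomials of degree at most $j$, viewed as functions on $X$. It grows slowly when $K$ is close to $n$, by the usual argument with standard monomials (cf.\ \cite{Smolensky}).

\begin{claim}
\label{cl:hilbert}
For every $X\subseteq\bits^n$, we have $h_X(K)\le\rho\,h_X(K-k)$.
\end{claim}

\begin{proof}
Order the sets $I\subseteq[n]$ by size, breaking ties by $\sum_{i\in I}2^i$. Call $I$ standard if the monomial $x^I$, as a function on $X$, is not a linear combination of earlier monomials. Then $h_X(j)$ is the number of standard sets of size at most $j$. If $I$ is not standard and $i\notin I$, multiplying the relation for $x^I$ by $x_i$ shows that $I\cup\{i\}$ is not standard. So subsets of standard sets are standard.

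Let $s_j$ be the number of standard sets of size $j$. Counting inclusions gives $js_j\le(n-j+1)s_{j-1}$, and hence $h_X(j)\le\frac{n+1}{j}h_X(j-1)$. Each of these factors with $K-k<j\le K$ is at most $4n/K$.
\end{proof}

The key point is that if a polynomial is much larger on one set than on another, then a polynomial of small height vanishes on one of the two sets. We have no control over which one, but this will not matter.

\begin{claim}
\label{cl:gap}
Let $a$ have degree at most $k$, and let $U,V\subseteq\bits^n$ be nonempty with $\min_U|a|>e^B\max_V|a|$. Then there is an integer polynomial $W$ of degree at most $K$, with $|W|\le e^{3B}$ on the cube, that vanishes identically on exactly one of $U$ and $V$.
\end{claim}

\begin{proof}
Let $d=h_{U\cup V}(K)$. We first show that
\begin{equation}
\label{eq:deficient}
 \min\{h_U(K),h_V(K)\}\le\Bigl(1-\frac1{4\rho}\Bigr)d.
\end{equation}
Suppose not. Choose $T\subseteq V$ so that the vectors $\Phi_K(y)$, $y\in T$, form a basis for the span of $\Phi_K(V)$. By Claim~\ref{cl:hilbert}, there is a set $T'\subseteq U$ with $3d/(4\rho)\le|T'|\le d$ whose vectors $\Phi_{K-k}(x)$ are linearly independent. Choose $T_0\subseteq T'$ so that $T\cup T_0$ indexes a basis for the span of $\Phi_K(T\cup T')$. Then $|T_0|\le d-|T|<d/(4\rho)$, so the set $T_1=T'\setminus T_0$ has more than $d/(2\rho)$ points.

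Expanding $\Phi_K(x)$ in this basis for each $x\in T_1$ gives a matrix $E\in\R^{T_1\times T}$ such that
\begin{equation}
\label{eq:interpolate}
 p(x)=\sum_{y\in T}E_{xy}\,p(y)\qquad(x\in T_1)
\end{equation}
for every polynomial $p$ of degree at most $K$ that vanishes on $T_0$.

Next, keep $|T'|$ coordinates of $\Phi_{K-k}$ on which the vectors of $T'$ form a basis. For $x\in T'$ and any point $y$, let $q_x(y)$ be the coefficient of the vector of $x$ when the vector of $y$ is expanded in this basis. Then $q_x$ is a polynomial of degree at most $K-k$ that equals $1$ at $x$ and $0$ on the rest of $T'$. Define $F\in\R^{T\times T_1}$ by $F_{yx}=q_x(y)$. By Lemma~\ref{lem:cramer}$(i)$, all minors of $E$ and $F$ are at most $d^{d/2}$ in absolute value.

Applying \eqref{eq:interpolate} to $p=aq_x$ for each $x\in T_1$ gives
\[
 \diag(a|_{T_1})=E\cdot\diag(a|_T)\cdot F.
\]
The Cauchy--Binet formula for the determinant of the right side has at most $2^d$ terms, so
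\[
 \bigl(\min_U|a|\bigr)^{|T_1|}\le(2d)^d\bigl(\max_V|a|\bigr)^{|T_1|}.
\]
As $B|T_1|\ge d\ln(2d)$, this contradicts the hypothesis and proves \eqref{eq:deficient}.

The rest is Siegel's lemma. Let $Y\in\{U,V\}$ attain the minimum in \eqref{eq:deficient}, and let $h=h_Y(K)$. Fix $h$ points of $Y$ whose vectors span $\Phi_K(Y)$, and $d$ monomials of degree at most $K$ that are independent on $U\cup V$. Put $H=\lfloor(2d)^{4\rho}\rfloor$. There are $(H+1)^d$ combinations of these monomials with coefficients in $\{0,\dots,H\}$. The number of possible value vectors on the $h$ points is at most
\[
 (2dH+1)^h<(2d)^h(H+1)^h\le(H+1)^d,
\]
where we used $d-h\ge d/(4\rho)$. So two distinct combinations agree on these points, and hence on $Y$. Their difference $W$ does not vanish on all of $U\cup V$, and $|W|\le dH\le(2d)^{4\rho+1}\le e^{3B}$.
\end{proof}

\begin{claim}
\label{cl:spread}
Let $t=\lceil8km\ln(n+1)\rceil$. For every nonempty $X\subseteq\bits^n$ there is an integer polynomial $W$ of degree at most $tK$, with $|W|\le e^{3tB}$ on the cube, such that $X'=\{x\in X:W(x)\ne0\}$ is nonempty and every $a_i$ has spread at most $2B$ on $X'$.
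\end{claim}

\begin{proof}
Suppose some $a_i$ has spread $\Lambda>2B$ on the current set, and let $\mu$ be the midpoint of the range of $\ln|a_i|$ there. Apply Claim~\ref{cl:gap} to its subsets
\[
 U=\{\ln|a_i|>\mu+B/2\}\qquad\text{and}\qquad V=\{\ln|a_i|\le\mu-B/2\},
\]
and delete the zeros of the resulting polynomial. The remaining set is nonempty and misses $U$ or $V$. So the spread of $a_i$ falls to at most $(\Lambda+B)/2\le3\Lambda/4$, and no other spread increases. The spreads start at no more than $(n+1)^{2k}$, so each $i$ is treated at most $8k\ln(n+1)$ times. We take $W$ to be the product of the polynomials used.
\end{proof}

\subsection{Degree Upper Bound}
Applying Lemma~\ref{lem:newman} directly on $X'$ would cost degree at least $B>n$. We now show how to get a degree that is sublinear in the spread.

\begin{claim}
\label{cl:local}
Let $m\ge2$ and $S\ge m+1$. Suppose that every $a_i$ has spread at most $S$ on a nonempty set $X$. Then there is a polynomial $P_0$ in $a_1,\dots,a_m$, of degree $O(m^{10}S^{m/(m+1)}\ln S)$, such that $fP_0\ge-e^{-S}$ on $X$ and $fP_0\ge1$ at some point of $X$.
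\end{claim}

\begin{proof}
We first fix parameters. Let $\xi=S^{-1/(2m+2)}$. By Chebyshev's estimate for primes, there is an integer $M=O(m^2\xi^{1-m}\ln S)$ such that $M\ge8m^2/\xi$ and $(M,2M]$ contains at least $4m\xi^{1-m}$ primes. Observe that $\xi^{1-m}\sqrt S=\xi^2S=S^{m/(m+1)}$. We can therefore choose an even integer $J=O(m^7S^{m/(m+1)}\ln S)$ such that, with $R=6mS/J$,
\begin{equation}
\label{eq:parameters}
 J\ge32M\sqrt S,\qquad \sqrt R\le\frac{\sqrt S}{4m},\qquad \xi\sqrt R\le\frac1{48m^3}.
\end{equation}

Write $\ell(x)=(\ln|a_1(x)|,\dots,\ln|a_m(x)|)$. Given $\alpha\in\{1\}\times[1,3]^{m-1}$, let $\theta=J\alpha$ and let $x^*$ maximize $\langle\theta,\ell(x)\rangle$ over $X$. Put
\[
 \delta(x)=\ell(x)-\ell(x^*),\qquad \tau(x)=-\langle\theta,\delta(x)\rangle\ge0.
\]
We will find $\alpha$ with two properties.
\begin{itemize}
\item[(A)] For all $x\in X$ and $j\ge2$, we have $|\delta_j(x)|\le2\sqrt{R\tau(x)}$.
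\item[(B)] For each $i\in[m]$ there is a vector $p_i$ of positive integers such that $p_{ij}$ is odd exactly when $j=i$, $p_{i1}\le4M$, and $|p_{ij}-p_{i1}\alpha_j|\le\xi$ for all $j\ge2$.
\end{itemize}
To this end, draw $\balpha_2,\dots,\balpha_m$ independently and uniformly from $[1,3]$.

\smallskip
\emph{Property (A) fails with probability at most $1/4$.} Let $\varphi(\theta)=\max_{x\in X}\langle\theta,\ell(x)\rangle$. Fix $j\ge2$ and all coordinates other than $\theta_j$. As a function of $\theta_j$, $\varphi$ is convex and piecewise linear, with slopes in an interval of length $S$. Its second derivative is thus a measure $\nu$ of total mass at most $S$. By the Hardy--Littlewood maximal inequality,
\[
 \nu\bigl([\theta_j-s,\theta_j+s]\bigr)\le2Rs\qquad\text{for all }s>0,
\]
except when $\theta_j$ lies in a set of Lebesgue measure at most $3S/R$. This exception has probability at most $3S/(2JR)=1/(4m)$. Outside it, $\varphi$ is differentiable in the $j$th coordinate at $\theta$, the derivative is $\ell_j(x^*)$, and
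\[
 \langle\theta+se_j,\ell(x)\rangle\le\varphi(\theta+se_j)\le\varphi(\theta)+s\,\ell_j(x^*)+Rs^2
\]
for all $s\in\R$ and $x\in X$. That is, $s\delta_j(x)\le\tau(x)+Rs^2$. Taking $s=\delta_j(x)/(2R)$ gives (A) for this $j$.

\smallskip
\emph{Property (B) fails with probability at most $1/2$.} Fix $i$, and let $c=1$ if $i=1$ and $c=2$ otherwise. Call a prime $q\in(M,2M]$ good if, for every $j\ge2$, the number $cq\balpha_j$ is within $\xi$ of an integer with the parity required of $p_{ij}$. A good prime gives a vector $p_i$ with $p_{i1}=cq$.

Each $c\balpha_j$ is uniform in $\R/2\Z$, so $q$ is good with probability $\xi^{m-1}$. Let $q'$ be another such prime. Given $cq\balpha_j$ modulo $2$, the residue of $cq'\balpha_j$ is uniform over $q$ equally spaced points of $\R/2\Z$. So $q$ and $q'$ are both good with probability at most $\xi^{m-1}(\xi+1/M)^{m-1}$. The expected number of good primes is at least $4m$. By the second moment method, the probability that there is none is at most
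\[
 \frac1{4m}+\Bigl(1+\frac1{\xi M}\Bigr)^{m-1}-1\le\frac1{2m}.
\]

\smallskip
\emph{The polynomial.} Fix $\alpha$ satisfying (A) and (B). Choose even integers $b_j$ with $b_1=\theta_1=J$ and $|b_j-\theta_j|\le1$. Let $Q$ be given by Lemma~\ref{lem:newman} with $w=\lceil\sqrt S\rceil$, so that $r\le12m\sqrt S$. Define
\[
 z_i(x)=\prod_{j=1}^m\Bigl(\frac{a_j(x)}{|a_j(x^*)|}\Bigr)^{p_{ij}},
 \qquad
 P_0(x)=Q\bigl(z_1(x),\dots,z_m(x)\bigr)\prod_{j=1}^m\Bigl(\frac{a_j(x)}{|a_j(x^*)|}\Bigr)^{b_j}.
\]
Since $p_{ij}\le13M$, the degree of $P_0$ in the $a_j$ is at most $13m^2rM+m(3J+1)=O(m^3J)$, as required. The parities ensure that $\sgn z_i=\sgn a_i$ and that the last product is positive. At $x^*$ this product is $1$ and every $|z_i|$ is $1$, so $f(x^*)P_0(x^*)\ge1$.

Now fix $x\in X$ and write $\tau=\tau(x)$. The vector $p_i-(p_{i1}/J)\theta$ has first coordinate $0$, and its other coordinates are at most $\xi$ in absolute value. As $\ln|z_i(x)|=\langle p_i,\delta(x)\rangle$, property (A) gives
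\begin{equation}
\label{eq:z}
 \Bigl|\,\ln|z_i(x)|+\frac{p_{i1}}{J}\,\tau\Bigr|\le2m\xi\sqrt{R\tau}.
\end{equation}
If $\tau\le4S$, then \eqref{eq:parameters} and \eqref{eq:z} show that
\[
 \bigl|\ln|z_i(x)|\bigr|\le\frac{16MS}{J}+4m\xi\sqrt{RS}\le\sqrt S\le w,
\]
and so $f(x)P_0(x)>0$ by Lemma~\ref{lem:newman}$(i)$.

Suppose instead that $\tau>4S$. By \eqref{eq:z} we have $\ln|z_i(x)|\le2m\xi\sqrt{R\tau}$, and by (A) we have $\langle b,\delta(x)\rangle\le-\tau+2m\sqrt{R\tau}$. Lemma~\ref{lem:newman}$(ii)$ and \eqref{eq:parameters} then give
\[
 \ln|P_0(x)|\le m+1-\tau+2m(1+mr\xi)\sqrt{R\tau}\le m+1-\tau+\sqrt{S\tau}\le m+1-\frac\tau2\le-S.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}$(i)$]
If $m=1$ we can use a multiple of $a_1$, so let $m\ge2$. Put $K=\lceil4n^{km/(km+1)}\rceil+2k$. If $K>n$, then $f$ itself has small enough degree. Otherwise, given $X$, take $W$ and $X'$ from Claim~\ref{cl:spread}. Apply Claim~\ref{cl:local} to $X'$ with $S=7tB$, and let $P=W^2P_0$.

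The polynomial $P$ vanishes on $X\setminus X'$. On $X'$ we have $1\le W^2\le e^{6tB}$, because $W$ takes integer values. Hence $\max_X|P|\ge1$, and $fP\ge-e^{-tB}\ge-n^{-n}$ on $X$.

It remains to bound the degree. Our choice of $K$ gives $\rho\le n^{k/(km+1)}$, and thus
\[
 S\le(km\log n)^{O(1)}\cdot n^{k(m+1)/(km+1)}.
\]
So $P$ has degree at most
\[
 2tK+O\bigl(km^{10}S^{m/(m+1)}\ln S\bigr)\le(km\log n)^{O(1)}\cdot n^{km/(km+1)}.\qedhere
\]
\end{proof}

When only $a_1$ has large weights, it is enough to look where $|a_1|$ is largest. The following claim and Theorem~\ref{thm:formal}$(ii)$ prove Theorem~\ref{thm:one}.

\begin{claim}
The functions in Theorem~\ref{thm:one} are $(\Delta,D_\Delta^{-9})$-representable for some $\Delta=O(km^2(\log\omega+k\log n))$.
\end{claim}

\begin{proof}
Given $X$, let $z_1=a_1/\max_X|a_1|$, and let $z_i=2a_i+1$ for $i\ge2$. Then $\sgn z_i=\sgn a_i$ for all $i$, and $1\le|z_i|\le2\omega+1$ for $i\ge2$. Take $Q$ from Lemma~\ref{lem:newman} with $w=\lceil\ln(2\omega+1)+27k\ln(n+1)\rceil$. The polynomial $P=z_1^{2mr}Q(z)$ has degree at most $\Delta=3kmr=18km^2w$.

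On $X$, we have $fP>0$ wherever $|z_1|\ge e^{-w}$, and $fP\ge1$ where $|z_1|=1$. At the other points of $X$,
\[
 |P|\le2^{m+1}e^{(m-1)rw-2mrw}\le e^{-mrw}\le(n+1)^{-9\Delta}\le D_\Delta^{-9}.\qedhere
\]
\end{proof}

\subsection{Statistical Query Upper Bound}
The polynomial $P$ is useful only if the points where it is large have noticeable probability. We arrange this for all polynomials at once by removing outliers, following \cite{BFKV,DV}. Since representability applies to every set $X$, it does not matter which points are removed. We give the details in the form needed for statistical queries.

\begin{proof}[Proof of Theorem~\ref{thm:formal}$(ii)$]
Write $D=D_\Delta\ge n$ and $\Phi=\Phi_\Delta$. By Theorem~\ref{thm:boosting}, it suffices to achieve advantage $D^{-10}$ with complexity $\poly(D)$. Put
\[
 \gamma=D^{-8},\qquad\beta=\frac1{20D},\qquad\Gamma=D^{D+5}.
\]
The learner maintains a set $X$ and an invertible matrix $A\in\R^{D\times D}$ such that
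\begin{equation}
\label{eq:invariant}
 \|A\Phi(x)\|\le1\quad\text{for all }x\in X,\qquad\|A\|_F\le\Gamma.
\end{equation}
Initially $X=\bits^n$ and $A=I/D$. In each round, it uses $D^2$ queries to compute a symmetric matrix $\widehat\Sigma$ within $\gamma$, in operator norm, of
\[
 \Sigma=\E_{\bx\sim\calD}\bigl[\mathbf 1_X(\bx)\,A\Phi(\bx)\Phi(\bx)^\top A^\top\bigr]+\Gamma^{-2}AA^\top.
\]
If $\widehat\Sigma\succeq2\gamma I$, it stops. Otherwise it approximates a bottom eigenvector of $\widehat\Sigma$, obtaining a vector $u$ with $O(\log D)$-bit entries, $1/2\le\|u\|\le1$, and $u^\top\Sigma u\le4\gamma$. It then makes the updates
\[
 X\leftarrow\{x\in X:\langle u,A\Phi(x)\rangle^2\le\beta\},
 \qquad
 A\leftarrow\frac{(I+uu^\top)A}{1+2\beta},
\]
in this order.

For every vector $y$ we have $\|(I+uu^\top)y\|^2\le\|y\|^2+3\langle u,y\rangle^2$. Also, before the update, $\|A^\top u\|^2\le4\gamma\Gamma^2\le\beta\Gamma^2$. Since $1+3\beta\le(1+2\beta)^2$, both parts of \eqref{eq:invariant} are preserved. Each update multiplies $\det A$ by at least $\frac54e^{-1/10}>1.1$. The determinant starts at $D^{-D}$ and never exceeds $\Gamma^D$, so there are $O(D^2\log D)\le D^3$ rounds. In particular, all numbers have $\poly(D)$ bits and membership in $X$ can be tested in time $\poly(D)$. By Markov's inequality, each round removes probability at most $4\gamma/\beta=80D^{-7}$. So the final set $X$ is nonempty, and the final matrix satisfies $\Sigma\succeq\gamma I$.

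Let $P$ be the polynomial that representability provides for this $X$. Choose $h_X(\Delta)$ points of $X$ and as many monomials that give a nonsingular evaluation matrix, and interpolate $P$ at these points. As $|P|\le1$ on $X$, Cramer's rule gives a vector $w$ with $\|w\|\le D^D$ and $P=\langle w,\Phi\rangle$ on all of $X$. Define $v$ by $A^\top v=w$. Then $P=\langle v,A\Phi\rangle$ on $X$, so $\|v\|\ge\max_X|P|=1$ by \eqref{eq:invariant}. It follows that
\[
 \E[\mathbf 1_XP^2]=v^\top\Sigma v-\Gamma^{-2}\|w\|^2\ge\gamma\|v\|^2-D^{-10}\ge\frac\gamma2\|v\|.
\]
On $X$ we have $fP\ge|P|-2D^{-9}\ge P^2-2D^{-9}$, and therefore
\[
 \bigl\langle v,\ \E[\mathbf 1_X\,f\,A\Phi]\bigr\rangle=\E[\mathbf 1_XfP]\ge\frac\gamma2\|v\|-2D^{-9}\ge\frac\gamma4\|v\|.
\]
Thus one of the $2D$ functions $\psi=\pm\mathbf 1_X\cdot(A\Phi)_i$, each with values in $[-1,1]$, satisfies $\E[f\psi]\ge\gamma/(4\sqrt D)\ge D^{-9}$.

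Finally, the average of $\sgn(\psi-s)$ over the thresholds $s=-1+2jD^{-10}$, for $1\le j\le D^{10}$, is within $2D^{-10}$ of $\psi$ at every point. So one of these Boolean functions has correlation at least $D^{-9}/2$ with $f$. The learner estimates the correlation of all $2D^{11}$ candidates to within $D^{-9}/8$ and outputs the best. This hypothesis has advantage at least $D^{-9}/8\ge D^{-10}$.
\end{proof}

\begin{flushleft}
\begin{thebibliography}{DKMRT26}

\bibitem[ABFR94]{ABFR}
J.~Aspnes, R.~Beigel, M.~Furst, and S.~Rudich.
The expressive power of voting polynomials.
\emph{Combinatorica}, 14(2), 1994.

\bibitem[AD98]{AD}
J.~A. Aslam and S.~E. Decatur.
General bounds on statistical query learning and PAC learning with noise via hypothesis boosting.
\emph{Information and Computation}, 141(2), 1998.

\bibitem[APS26]{APS}
J.~Alman, S.~Patel, and R.~A. Servedio.
Learning functions of halfspaces.
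arXiv:2603.08700, 2026.

\bibitem[BFKV98]{BFKV}
A.~Blum, A.~Frieze, R.~Kannan, and S.~Vempala.
A polynomial-time algorithm for learning noisy linear threshold functions.
\emph{Algorithmica}, 22, 1998.

\bibitem[BJ26]{BJ}
M.~Bun and M.~Juvekar.
$\mathsf{UPP}^{\mathrm{cc}}$ is not closed under intersection.
arXiv:2610.37634, 2026.

\bibitem[BRS95]{BRS}
R.~Beigel, N.~Reingold, and D.~Spielman.
PP is closed under intersection.
\emph{Journal of Computer and System Sciences}, 50(2), 1995.

\bibitem[DKMRT26]{DKMRT}
I.~Diakonikolas, D.~M. Kane, M.~Ma, L.~Ren, and T.~Tran.
Beyond multi-index models: Learning intersections of degree-2 PTFs.
arXiv:2611.05114, 2026.

\bibitem[DKR25]{DKR}
I.~Diakonikolas, D.~M. Kane, and L.~Ren.
Faster algorithms for agnostically learning disjunctions and their implications.
arXiv:2504.15244, 2025.

\bibitem[DV04]{DV}
J.~Dunagan and S.~Vempala.
Optimal outlier removal in high-dimensional spaces.
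\emph{Journal of Computer and System Sciences}, 68(2), 2004.

\bibitem[FKS]{FKS}
V.~Feldman, P.~Kamath, and N.~Srebro.
Invited open problem: Is the power of deep learning over linear models inherently distribution dependent?

\bibitem[Kea98]{Kearns}
M.~Kearns.
Efficient noise-tolerant learning from statistical queries.
\emph{Journal of the ACM}, 45(6), 1998.

\bibitem[KOS04]{KOS}
A.~R. Klivans, R.~O'Donnell, and R.~A. Servedio.
Learning intersections and thresholds of halfspaces.
\emph{Journal of Computer and System Sciences}, 68(4), 2004.

\bibitem[KS04]{KS}
A.~R. Klivans and R.~A. Servedio.
Learning DNF in time $2^{\widetilde O(n^{1/3})}$.
\emph{Journal of Computer and System Sciences}, 68(2), 2004.

\bibitem[Lu26]{Lu}
S.~Lu.
Learning intersections of two halfspaces.
arXiv:2612.19653, 2026.

\bibitem[Mur71]{Muroga}
S.~Muroga.
\emph{Threshold Logic and Its Applications}.
Wiley, 1971.

\bibitem[New64]{Newman}
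D.~J. Newman.
Rational approximation to $|x|$.
\emph{Michigan Mathematical Journal}, 11(1), 1964.

\bibitem[Pat26]{Patel}
S.~Patel.
A separation between distribution-free SQ learning and dimension complexity.
arXiv:2609.19780, 2026.

\bibitem[Pod09]{Podolskii}
V.~V. Podolskii.
Perceptrons of large weight.
\emph{Problems of Information Transmission}, 45(1), 2009.

\bibitem[She13]{Sherstov}
A.~A. Sherstov.
Optimal bounds for sign-representing the intersection of two halfspaces by polynomials.
\emph{Combinatorica}, 33(1), 2013.

\bibitem[Smo93]{Smolensky}
R.~Smolensky.
On representations by low-degree polynomials.
In \emph{FOCS}, 1993.

\end{thebibliography}
\end{flushleft}

\end{document}
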